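\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsthm,amsmath,amssymb,stmaryrd,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathcal{A}}
\newcommand\BC{\mathbf{C}}
\newcommand\Len{\mathbf{L}}
\newcommand\eps{\varepsilon}
\newcommand\Lip{\textnormal{Lip}}
\newcommand\dist{\textnormal{dist}}
\newcommand\ext{\mathrm{d}}
\newcommand\del{\partial}
\renewcommand{\div}{\textnormal{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of epsilon-regularity for stationary Lipschitz graphs]{The Failure of Epsilon-Regularity for Stationary Lipschitz Graphs of Multiplicity at Least Three}
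\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Becker-Kahn, Minter and Wickramasekera proved that stationary Lipschitz $2$-valued graphs satisfy an $\eps$-regularity theorem of Allard type. Krummel, Minter and Wickramasekera suggested that the same is true of $Q$-valued graphs for every $Q$. We show that this is false for every $Q\geq 3$, in every dimension and codimension $\geq 2$, however small the Lipschitz constant. The counterexample is a $3$-valued graph in $\R^4$ which approaches its tangent cone, a union of three planes, at the rate $1/|\log r|$.

Two further examples, both in $\R^3$ and both with stable regular part, show that weaker forms of the conclusion also fail. The first is an entire stationary Lipschitz $6$-valued graph which grows sublinearly but is not a union of planes. Thus the slope of a stationary Lipschitz multi-valued graph need not be small when its height is small. The second is a branch point of frequency one and density $8$, at which the tangent plane is approached at the rate $|\log r|^{-1/2}$. At higher densities the exponent $1/2$ can be replaced by arbitrarily small ones.
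\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Allard's theorem \cite{All72} makes three assertions about a stationary integral varifold lying close to a plane of multiplicity one. The varifold is a graph; the slope of the graph is bounded by a multiple of its $L^2$ height; and the graph approaches each of its tangent planes at a power rate. Near a plane of multiplicity $Q\geq2$ the first assertion is false, as one sees by shrinking a catenoid. It is natural to ask whether necks of this kind are the only obstacle. If the varifold is \emph{known} to be a Lipschitz $Q$-valued graph, do the other two assertions survive?

For $Q=2$ they do, by a theorem of Becker-Kahn, Minter and Wickramasekera \cite{BKMW25} (see also \cite{BK17}). Minter and Wickramasekera \cite{MW24} had earlier obtained conclusions of the same type, for all $Q$, for stable codimension one varifolds without classical singularities of density $<Q$. Krummel, Minter and Wickramasekera \cite{KMW26} isolated these conclusions as the \emph{$\eps$-regularity property}. They proved that in a class with this property the branch set has codimension at least two. A key point in their proof is that the property excludes branch points of frequency one. They suggested that stationary Lipschitz $Q$-valued graphs have the property for every $Q$, and gave this as a reason for their general framework \cite[Remarks 1.1 and 1.5]{KMW26}.

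There are now positive results for all $Q$ under stronger regularity hypotheses. Stanbury \cite{Sta26} and Luchese \cite{Luc26b} prove $C^{1,\alpha}$ regularity for $W^{2,2}$ stationary graphs of small slope, and Luchese \cite{Luc26a} bounds the dimension of the branch set of $C^{1,\alpha}$ stationary graphs. For arbitrary stationary integral varifolds in Euclidean space, the preprint \cite{OAI26} shows that the singular set has codimension at least one. None of these results addresses the estimates above for graphs which are only Lipschitz.

In the present work we show that the $\eps$-regularity property of Lipschitz graphs is special to multiplicity two.

\subsection{Main results}

We write $\mathbf{v}(u)$ for the varifold associated to the graph of a Lipschitz function $u:\Omega\subset\R^n\to\A_Q(\R^k)$. We set $P_0:=\R^n\times\{0\}$ and
$$\hat{E}_V^2:=\int_{B^n_1(0)\times\R^k}\dist^2(x,P_0)\,\ext\|V\|(x).$$

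\begin{defn}[{\cite[Definition 1.2]{KMW26}}]\label{defn:eps}
A class $\mathcal{V}$ of stationary integral $n$-varifolds in $B_2^{n+k}(0)$ has the \emph{$\eps$-regularity property up to multiplicity $Q$} if there are $\eps,\alpha\in(0,1)$ and $C<\infty$ as follows. Let $V\in\mathcal{V}$ be non-zero, with mass ratio less than $Q+1/2$ in $B_2^{n+k}(0)$ and with $\hat{E}_V<\eps$. Then the part of $V$ in $B^{n+k}_{15/8}(0)$ lying over $B^n_{1/2}(0)$ is the graph of a Lipschitz $Q'$-valued function $u$, where $Q'\leq Q$, and:
\begin{itemize}
\item[(A)] $\sup|u|+\Lip(u)\leq C\hat{E}_V$;
\item[(B)] $u$ is generalised-$C^{1,\alpha}$; in particular, at each point $x$ its graph has a unique tangent cone $\BC_x$, which is a union of half-planes;
\item[(C)] on the set of singular points $x$ of density $Q'$, the cone $\BC_x$ is $\alpha$-H\"older in $x$ with constant $C\hat E_V$, and for $r\in(0,1/4)$,
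$$r^{-n-2}\int_{B^{n+k}_r(x)}\dist^2(y,x+\BC_x)\,\ext\|V\|(y)\leq C\hat{E}_V^2r^{2\alpha}.$$
\end{itemize}
\end{defn}

In \cite{KMW26} the last integral is taken over a cylinder, which gives a formally stronger condition. Let $\mathcal{V}_{L,Q}$ be the class of stationary integral $n$-varifolds in $B^{n+k}_2(0)$ which are graphs, over some $n$-plane, of functions with at most $Q$ values and Lipschitz constant at most $L$.

Our first theorem shows that (C) fails in multiplicity three.

\begin{thmx}\label{thm:A}
For every $L>0$ there is a function $u:B^2_2(0)\to\A_3(\R^2)$ with $\Lip(u)\leq L$ such that $V=\mathbf{v}(u)$ is stationary and:
\begin{enumerate}
\item[(i)] $V$ has a unique tangent cone $\BC$ at $0$, which is a sum of three distinct planes;
\item[(ii)] there is $C<\infty$ such that, for all small $r>0$,
$$\frac{C^{-1}}{|\log r|^2}\leq r^{-4}\int_{B^4_r(0)}\dist^2(x,\BC)\,\ext\|V\|(x)\leq\frac{C}{|\log r|^2}.$$
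\end{enumerate}
\end{thmx}

This determines exactly when the property holds in higher codimension.

\begin{corollary}\label{cor:sharp}
Let $n,k,Q\geq2$ and $L>0$. Then $\mathcal{V}_{L,Q}$ has the $\eps$-regularity property up to multiplicity $Q$ if and only if $Q=2$.
\end{corollary}

\begin{proof}
The case $Q=2$ is the theorem of \cite{BKMW25}, in the form recorded in \cite[Section 1.1]{KMW26}. For $Q\geq3$, take the product with $\R^{n-2}$ of a varifold from Theorem \ref{thm:A}, and view it in $\R^{n+k}$. If its Lipschitz constant is small enough, it belongs to $\mathcal{V}_{L,Q}$ and satisfies the hypotheses of Definition \ref{defn:eps} for any given $\eps$, with $Q'=3$. The origin is a singular point of density $3$ at which (C) fails for every $C$ and $\alpha$.
\end{proof}

One could still hope to keep the gradient estimate (A), or to keep power decay at branch points. Neither is possible, even for surfaces in $\R^3$.

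\begin{thmx}\label{thm:B}
There is a function $u:\R^2\to\A_6(\R)$ with $\Lip(u)\leq5$ such that $\mathbf{v}(u)$ is stationary and:
\begin{enumerate}
\item[(i)] $|u(x)|=o(|x|)$ and $|Du(x)|\to0$ as $|x|\to\infty$;
\item[(ii)] $u(0)=6\llbracket0\rrbracket$, and the unique tangent cone to $\mathbf{v}(u)$ at $0$ is not a union of half-planes.
\end{enumerate}
Consequently the graphs $V_R$ of $u_R(x):=R^{-1}u(Rx)$ converge to $6|P_0|$ as $R\to\infty$, and $\hat{E}_{V_R}\to0$, whilst $\Lip(u_R|_{B^2_{1/2}(0)})$ stays bounded away from zero.
\end{thmx}

Thus (A) and (B) both fail, and (A) remains false if $C\hat E_V$ is replaced by any modulus of continuity of $\hat E_V$.

\begin{thmx}\label{thm:C}
For $\ell=1$, and for infinitely many other positive integers $\ell$, there is $Q=Q(\ell)$, with $Q(1)=8$, for which the following holds. For every $L>0$ there is $u:B^2_2(0)\to\A_Q(\R)$ with $\Lip(u)\leq L$ such that $\mathbf{v}(u)$ is stationary and the functions
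$$x\mapsto|\log r|^{\frac{1}{2\ell}}\,\frac{u(rx)}{r}$$
converge uniformly on $B^2_1(0)$, as $r\downarrow0$, to a non-zero function which is homogeneous of degree one. In particular, $0$ is a branch point of frequency one with unique tangent cone $Q|P_0|$.
\end{thmx}

\begin{remark}
The varifolds in Theorems \ref{thm:B} and \ref{thm:C} have stable regular part, because the vertical component of the upward normal is a positive Jacobi field there. They also carry integral currents without boundary. Hence the hypothesis in \cite{MW24} which forbids classical singularities of density $<Q$ cannot be replaced by orientability, or even by the assumption that the varifold is a Lipschitz graph.
\end{remark}

\begin{remark}
Two-dimensional area minimising currents always approach their tangent cones at a power rate \cite{Whi83}. In dimension $n$, their branch points of frequency one form an $\mathcal{H}^{n-2}$-null set \cite{DLMS23,KW23}. Taking products in Theorem \ref{thm:C} shows that for stationary integral varifolds this set can be an $(n-2)$-dimensional plane.

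Other pathologies of stationary varifolds have been produced using non-integer multiplicities \cite{Kol15} or specially chosen smooth metrics \cite{DLHLS26}. The present examples have integer multiplicity, lie in Euclidean space, and consist of finitely many minimal surfaces meeting along finitely many curves.
\end{remark}

\begin{remark}
We do not know the least multiplicities for which the phenomena of Theorems \ref{thm:B} and \ref{thm:C} occur. In codimension one our results disprove the $\eps$-regularity property for $Q\geq 8$ and all $L$, and for $Q\geq6$ and $L\geq5$. The remaining codimension one cases are open.
\end{remark}

\subsection{Overview of the proof}

The sheets of a stationary Lipschitz graph may meet along a curve without continuing smoothly across it. All three examples come from the interaction of several such curves at one point.

For Theorem \ref{thm:A}, take three planes in $\R^4$ such that the middle one meets each of the others in a line. One may bend the four half-planes along either line and remain stationary. One may also tilt the outer planes relative to one another. At a suitable configuration these three deformations, with parameters $\xi,\eta,\zeta$, change the length of the link by $-4\xi\eta\zeta$ to leading order. So this union of planes is not an integrable cone. Adams and Simon \cite{AS88} showed, for cones with smooth link, that a cubic obstruction of this kind produces logarithmically converging minimal surfaces. We adapt their scheme to links with vertices.

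For Theorems \ref{thm:B} and \ref{thm:C} we impose enough symmetry that the junction curves lie in fixed vertical planes. Stationarity then becomes a scalar transmission problem for the minimal surface equation, which has a comparison principle. There is a family $U_a$ of piecewise linear functions which solve this problem except for a force $f(a)$ along the junction. The sign of $f$ determines whether the slope of a solution grows or decays towards the origin. A simple choice of multiplicities makes $f$ negative between two of its zeros, and this gives Theorem \ref{thm:B}. Linear relations in cyclotomic fields let us make $f$ vanish to high order at $0$, and this gives Theorem \ref{thm:C}.

\textbf{Organisation of paper:} Section \ref{sec:prelim} records the stationarity criterion we use. Theorem \ref{thm:A} is proved in Section \ref{sec:nets}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:fans}, which is independent of Section \ref{sec:nets}.

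\section{Preliminaries}\label{sec:prelim}

The space $\A_Q(\R^k)$ carries Almgren's metric. On a convex domain, a Lipschitz function $u=\sum_i\llbracket u_i\rrbracket$ therefore satisfies $\Lip(u)^2\leq\operatorname{ess\,sup}\sum_i|Du_i|^2$. The letters $c,C$ denote positive constants which may change from line to line.

\begin{lemma}\label{lemma:balance}
Let $U\subset\R^d$ be an open neighbourhood of $0$. Let $\Sigma_1,\dotsc,\Sigma_J$ be relatively closed $C^1$ surfaces with boundary in $U\setminus\{0\}$, minimal in their interiors, with $\mathcal{H}^2(\Sigma_j\cap B_r(0))=O(r^2)$. Give $\Sigma_j$ a positive integer weight $m_j$. Suppose that the boundaries are made up of finitely many curves, and that along each curve the weighted sum of the outward unit conormals vanishes. Then $\sum_jm_j|\Sigma_j|$ is stationary in $U$.
\end{lemma}

\begin{proof}
For vector fields supported away from $0$ this is the divergence theorem. Cutting off a general vector field in $B_r(0)$ changes the first variation by $O(r)$.
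\end{proof}

\section{Logarithmic Convergence to Three Planes}\label{sec:nets}

\subsection{Cones over geodesic nets}

Let $\Gamma$ be a finite graph and $\gamma:\Gamma\to S^{d-1}$ an embedding whose restriction to each edge is a geodesic with arc-length parameter $s$. We assume that at each vertex the outgoing unit tangents sum to zero and do not all lie on one line.

Let $\mathcal{X}$ be the space of Lipschitz maps $X:\Gamma\to\R^d$ with $X\cdot\gamma=0$. Put $\gamma_X:=(\gamma+X)/|\gamma+X|$, and let $\Len(X)$ be the length of $\gamma_X$. On each edge, let $X^\perp$ be the component of $X$ orthogonal to $\gamma'$. The function $\Len$ is smooth near $0\in\mathcal{X}$, with $D\Len(0)=0$ and
\begin{equation}\label{E:index}
D^2\Len(0)[X,Z]=\int_\Gamma\del_sX^\perp\cdot\del_sZ^\perp-X^\perp\cdot Z^\perp.
\end{equation}

A \emph{normal field} is a field of the form $v=X^\perp$ with $X\in\mathcal{X}$. Since the edges at a vertex $p$ are not all parallel, $X(p)$ is a linear function of the limits of $v$ at $p$. Hence there is a unique $\hat{v}\in\mathcal{X}$ with normal part $v$ such that $\hat v\cdot\gamma'$ is affine on each edge.

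Write $\del_\nu$ for the outward derivative at an end of an edge. Let $K$ be the finite-dimensional space of normal fields satisfying
$$v_{ss}+v=0\ \text{ on each edge},\qquad\sum_{e\ni p}\del_\nu v|_e=0\ \text{ at each vertex }p,$$
with the $L^2$ inner product. The null space of \eqref{E:index} is $\{X:X^\perp\in K\}$.

For a normal field $v(t,s)$ depending on a parameter $t$, let $\|v\|_t$ be the sum over the edges $e$ of its norms in $C^{2,1/2}([t,t+1]\times e)$.

\begin{prop}\label{prop:AS}
Suppose there is a smooth curve $\tau\mapsto X_\tau\in\mathcal{X}$, with $X_0=0$ and with initial velocity in the null space of \eqref{E:index}, such that
$$\Len(X_\tau)=\Len(0)+c_0\tau^3+o(\tau^3),\qquad c_0\neq0.$$
Then there are $z_0\in K\setminus\{0\}$, $T>0$ and normal fields $v(t,\cdot)$, $t\geq T$, such that $\|v-z_0/t\|_t=o(1/t)$ and the surface
$$(t,s)\mapsto e^{-t}\gamma_{\hat{v}(t)}(s)$$
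defines a stationary integral varifold in $B^d_{e^{-T}}(0)$.
\end{prop}

\begin{proof}
\textbf{Step 1: The equation.} For a small family $X(t)\in\mathcal{X}$, the surface $e^{-t}\gamma_{X(t)}$ has area
$$\int e^{-2t}\int_\Gamma\sqrt{|\del_s\gamma_X|^2(1+|\del_t\gamma_X|^2)-(\del_s\gamma_X\cdot\del_t\gamma_X)^2}\,\ext s\,\ext t.$$
Suppose $X$ is $C^2$ over each edge. The derivative of the area in a direction $Z(t)\in\mathcal{X}$, compactly supported in $t$, has the form
$$\int e^{-2t}\Big(\int_\Gamma H(X)\cdot Z+\sum_pb_p(X)\cdot Z(p)\Big)\ext t.$$
Here $H(X)\perp\gamma$ is a smooth second order differential expression in $X$, and $b_p(X)\perp\gamma(p)$ is a smooth first order one.

Area is unchanged by reparameterisation in $s$. So $H(X)$ is orthogonal to a vector of the form $\gamma'+O(|X|+|X_s|)$, which gives
\begin{equation}\label{E:tangential}
|H(X)\cdot\gamma'|\leq C(|X|+|X_s|)\,|H(X)^\perp|.
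\end{equation}
Define
$$\mathcal{M}(v):=\big(H(\hat{v})^\perp,\,(b_p(\hat{v}))_p\big).$$
If $\mathcal{M}(v)=0$, then $H(\hat v)=0$ by \eqref{E:tangential}. The mean curvature of each face, and the sum of the conormals along each junction curve, are then orthogonal to the spheres about $0$. They are also orthogonal to the face or the curve in question, which is transverse to these spheres. Hence they vanish, and Lemma \ref{lemma:balance} applies. So it suffices to solve $\mathcal{M}(v)=0$.

For a pair $(h,b)$, let $\|(h,b)\|_t$ be its norm in $C^{0,1/2}\times C^{1,1/2}$ over $[t,t+1]$. For these norms $\mathcal{M}$ is smooth near $0$. It is local in $t$ and commutes with translations in $t$. We have $\mathcal M(0)=0$, and by \eqref{E:index} the linearisation at $0$ is
$$\mathcal{J}v=\Big(-v_{tt}+2v_t-v_{ss}-v,\ \Big(\sum_{e\ni p}\del_\nu v|_e\Big)_p\Big).$$
Put $\langle(h,b),v\rangle:=\int_\Gamma h\cdot v+\sum_pb_p\cdot\hat{v}(p)$. Define $\Pi(h,b)\in K$ by requiring that $\int_\Gamma\Pi(h,b)\cdot z=\langle(h,b),z\rangle$ for all $z\in K$. We identify $z\in K$ with the pair $(z,0)$, so that $\Pi$ is a projection. If $a(t)\in K$ for all $t$, then $\mathcal{J}a=-a''+2a'$. If $w(t)$ is $L^2$-orthogonal to $K$ for all $t$, then integration by parts gives $\Pi\mathcal{J}w=0$.

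\textbf{Step 2: The cubic term.} When $X$ does not depend on $t$, the pair $(H(X),b(X))$ represents $D\Len(X)$. Let $X$ be a null vector of \eqref{E:index} which is smooth on each edge. Then $H(\tau X)=O(\tau^2)$, so $H(\tau X)\cdot\gamma'=O(\tau^3)$ by \eqref{E:tangential}. A field $Z\in\mathcal X$ with $Z^\perp=0$ vanishes at the vertices, and therefore
$$D^3\Len(0)[X,X,Z]=0\qquad\text{whenever }Z^\perp=0.$$
This extends to every null vector $X$, by approximating its tangential part in $W^{1,3}$. So, on the null space, $\frac16D^3\Len(0)[X,X,X]$ depends only on $X^\perp$. It defines a cubic form $g$ on $K$, and the same estimates give
\begin{equation}\label{E:gradient}
\Pi\mathcal{M}(z)=\nabla g(z)+O(|z|^3)\qquad\text{for }z\in K\text{ independent of }t.
\end{equation}

Taylor expansion along the given curve shows that $g$ takes the value $c_0\neq0$. Since $g$ is odd, it has a positive maximum on the unit sphere of $K$, at a point $\bar{z}$ say. Set
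$$z_0:=\frac{2\bar{z}}{3g(\bar{z})},\qquad B:=D^2g(z_0).$$
Then $\nabla g(z_0)=2z_0$, and $B$ is a symmetric operator on $K$.

\textbf{Step 3: Two linear problems.} In this step $T\geq2$, and the constants do not depend on $T$.

Fix $\sigma\in(0,1)$ such that $1+\sigma$ is not an eigenvalue of $B/2$. For $a:[T,\infty)\to K$ put
$$\mathcal{D}a:=(2-\del_t)\Big(\del_t+\frac{B}{2t}\Big)a,\qquad[a]:=\sup_{t\geq T}\big(t^{1+\sigma}|a(t)|+t^{2+\sigma}\|a'\|_{C^{1,1/2}([t,t+1])}\big).$$
Suppose $h:[T,\infty)\to K$ satisfies $\|h\|_{C^{0,1/2}([t,t+1])}\leq t^{-2-\sigma}$. Let $h_1(t):=\int_t^\infty e^{-2(t'-t)}h(t')\,\ext t'$. On the eigenspace of $B/2$ with eigenvalue $\mu$, put
$$a(t):=t^{-\mu}\int_{t_\mu}^t(t')^{\mu}h_1(t')\,\ext t',$$
where $t_\mu=T$ if $\mu>1+\sigma$ and $t_\mu=\infty$ otherwise. Then $\mathcal{D}a=h$ and $[a]\leq C$. We write $a=\mathcal{D}^{-1}h$.

For normal fields $w(t)\perp K$, put $[w]:=\sup_{t\geq T}t^2\|w\|_t$. Suppose that $\Pi(h,b)=0$ and $\|(h,b)\|_t\leq t^{-2}$ for $t\geq T$. We claim that $\mathcal{J}w=(h,b)$ has a solution $w=\mathcal{J}^{-1}(h,b)$, depending linearly on the data, with $w(t)\perp K$ and $[w]\leq C_1$.

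Extend the data by a linear extension operator in $t$, so that they vanish for $t\leq T-1$. Take an $L^2$-orthonormal basis of normal fields $\phi_j$ with $-\del_s^2\phi_j=\omega_j^2\phi_j$, $\omega_j\geq0$, and $\sum_{e\ni p}\del_\nu\phi_j|_e=0$. The $\phi_j$ are trigonometric on each edge, hence uniformly bounded, and $\omega_j$ grows linearly in $j$. For each $j$ with $\omega_j\neq1$, solve
$$-w_j''+2w_j'+(\omega_j^2-1)w_j=\langle(h,b),\phi_j\rangle$$
by convolution with the decaying fundamental solution. The characteristic roots $1\pm\omega_j$ are real and bounded away from $0$, so
$$(1+\omega_j)^2|w_j(t)|+(1+\omega_j)|w_j'(t)|\leq C\max\{t,T\}^{-2}.$$
Thus $w:=\sum_jw_j\phi_j$ converges uniformly and in $W^{1,2}_{\rm loc}$. It is a weak solution, and $|w|\leq C\max\{t,T\}^{-2}$.

Near a vertex $p$, measure $s$ from $p$ and regard $(w|_e)_{e\ni p}$ as a single vector-valued function. Its boundary value lies in the subspace $S_p:=\{(Y^{\perp_e})_{e\ni p}:Y\perp\gamma(p)\}$, and $b_p$ prescribes the $S_p$-component of its normal derivative. In a basis adapted to $S_p$, the system therefore splits into scalar Dirichlet and Neumann problems. The Schauder estimates \cite[Chapter 6]{GT} now give the claim.

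\textbf{Step 4: The fixed point.} We look for a solution
$$v=\frac{z_0}{t}+a+w,\qquad[a]\leq1,\quad[w]\leq\Lambda,$$
with $a(t)\in K$ and $w(t)\perp K$. Define $R_1,R_2$ by
$$\Pi\mathcal{M}(v)=\mathcal{D}a+R_1(a,w),\qquad(1-\Pi)\mathcal{M}(v)=\mathcal{J}w+R_2(a,w).$$
Then $R_2=(1-\Pi)(\mathcal{M}(v)-\mathcal{J}v)$. If $T\geq\Lambda$, then $\|v\|_t\leq C/t$, and so $\|R_2\|_t\leq C_0t^{-2}$ with $C_0$ independent of $\Lambda$. We fix $\Lambda:=C_0C_1$.

To estimate $R_1$, expand $\mathcal{M}$ to second order. The cubic remainder is $O(t^{-3})$. So is each quadratic term which contains $w$ or a $t$-derivative of $z_0/t+a$. The other quadratic terms are given by \eqref{E:gradient}. Hence
\begin{align*}
\Pi\mathcal{M}(v)&=-\frac{2z_0}{t^2}-a''+2a'+\nabla g\Big(\frac{z_0}{t}+a\Big)+O(t^{-3})\\
&=-a''+2a'+\frac{Ba}{t}+\nabla g(a)+O(t^{-3}).
\end{align*}
The first three terms of the last line equal $\mathcal{D}a+(Ba/2t)'$. Therefore $\|R_1\|_t\leq C(t^{-3}+t^{-2-2\sigma})$.

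Apply the same expansion to two pairs $(a,w)$ and $(\tilde a,\tilde w)$, and put $\delta:=[a-\tilde a]+[w-\tilde w]$. This gives
\begin{align*}
\|R_1(a,w)-R_1(\tilde{a},\tilde{w})\|_t&\leq C(t^{-3}+t^{-2-2\sigma})\,\delta,\\
\|R_2(a,w)-R_2(\tilde{a},\tilde{w})\|_t&\leq Ct^{-2-\sigma}\delta.
\end{align*}
So for large $T$ the map $(a,w)\mapsto(-\mathcal{D}^{-1}R_1,-\mathcal{J}^{-1}R_2)$ preserves the set $\{[a]\leq1,\ [w]\leq\Lambda\}$, and its Lipschitz constant is at most $C(T^{\sigma-1}+T^{-\sigma})<1$. Its fixed point solves $\mathcal{M}(v)=0$.
\end{proof}

\subsection{A non-integrable union of three planes}

Fix a small angle $\beta>0$. In $\R^4$ put
$$E_1:=\cos\beta\,e_2+\sin\beta\,e_4,\qquad E_2:=e_1,\qquad E_3:=e_2,\qquad E_4:=\cos\beta\,e_1+\sin\beta\,e_3.$$
Then $E_i\cdot E_{i+1}=0$ for $i=1,2,3$, and also $E_1\cdot E_4=0$. Let $\BC$ be the sum of the three planes $\mathrm{span}(E_i,E_{i+1})$. The middle plane is $P_0$. The other two are graphs over $P_0$ of slope $\tan\beta$, and they meet each other only at $0$.

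The link of $\BC$ is a net $\Gamma$ of the type considered above. Its vertices are $\pm E_2$ and $\pm E_3$. Its edges are four quarter circles, and four half circles with midpoints $\pm E_1$ and $\pm E_4$.

\begin{lemma}\label{lemma:cubic}
This net satisfies the hypothesis of Proposition \ref{prop:AS}.
\end{lemma}

\begin{proof}
Let $\xi,\eta,\zeta$ be small. Replace $E_4$ by the unit vector
$$\sqrt{1-\zeta^2/\sin^2\beta}\;E_4+(\zeta/\sin\beta)\,e_4,$$
which we continue to call $E_4$. We still have $E_i\cdot E_{i+1}=0$, but now $E_1\cdot E_4=\zeta$. Define
$$d_1:=-\eta(E_4-\zeta E_1),\qquad d_2:=\xi E_1,\qquad d_3:=\eta E_4,\qquad d_4:=-\xi(E_1-\zeta E_4).$$
Then $d_i\perp E_i$, so the eight points
$$p_i^\pm:=\pm\sqrt{1-|d_i|^2}\,E_i+d_i$$
lie on $S^3$. For $i=1,2,3$, join each of $p_i^\pm$ to each of $p_{i+1}^\pm$ by the shortest geodesic, with constant speed. This is a net $\gamma_X$, where $X=X(\xi,\eta,\zeta)\in\mathcal{X}$ is smooth in the parameters and $X(0)=0$.

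We check that the net is stationary on each coordinate axis. When $\xi=\eta=0$, it consists of three great circles. When $\eta=\zeta=0$, we have $d_1=d_3=0$ and $d_2=-d_4=\xi E_1$, and there are three kinds of point to consider.
\begin{itemize}
\item The neighbours of $p_2^\pm$, and those of $p_4^\pm$, come in antipodal pairs. So the unit tangents at these points cancel in pairs.
\item The two arcs at $p_1^\pm$ are consecutive arcs of the great circle in $\mathrm{span}(E_1,E_2)$.
\item The unit tangent at $p_3^\pm=\pm E_3$ towards a neighbour $p$ is $(p-(p\cdot E_3)E_3)/\sqrt{1-(p\cdot E_3)^2}$. The four neighbours have the same value of $|p\cdot E_3|$, and they sum to zero. So the four tangents sum to zero.
\end{itemize}
The case $\xi=\zeta=0$ is the same, with $i$ replaced by $5-i$. Thus $D\Len(X)=0$ along each axis, and all three partial derivatives of $X$ at $0$ are null vectors of $D^2\Len(0)$.

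Now take $\xi=\eta=\zeta=\tau$. An arc from $p$ to $q$ has length $\pi/2-\arcsin(p\cdot q)$. For each $i$, the four inner products of $p_i^\pm$ with $p_{i+1}^\pm$ have the form
$$d_i\cdot d_{i+1}\pm x,\qquad d_i\cdot d_{i+1}\pm x',\qquad\text{with }x,x'=O(\tau).$$
Moreover $d_1\cdot d_2=d_3\cdot d_4=0$, and $d_2\cdot d_3=\xi\eta\zeta=\tau^3$. Since $\arcsin$ is odd,
$$\Len(X(\tau,\tau,\tau))=6\pi-4\tau^3+O(\tau^5).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $V$ be the varifold given by Proposition \ref{prop:AS} and Lemma \ref{lemma:cubic}. It is the sum of the images of discs in the three planes of $\BC$ under the map
$$r\gamma(s)\mapsto r\gamma_{\hat{v}(-\log r)}(s).$$
On the disc of radius $r_0$ in each plane, this map differs from the inclusion by a map with Lipschitz constant $O(1/|\log r_0|)$. Hence $\BC$ is the unique tangent cone at $0$. Also, near $0$, each of the three images is a graph over $P_0$ with Lipschitz constant at most $2\tan\beta$. After choosing $\beta$ small and dilating, we obtain $u$ on $B_2^2(0)$ with $\Lip(u)\leq L$.

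Every point of $V$ at a small distance $r$ from $0$ lies within $Cr/|\log r|$ of $\BC$. Choose a compact arc in the interior of an edge on which $z_0\neq0$. Over this arc the distance to $\BC$ is at least $cr/|\log r|$ for small $r$. Integrating these two bounds gives (ii).
\end{proof}

\section{Examples in Codimension One}\label{sec:fans}

\subsection{The minimal surface equation on a fan}

A \emph{fan} is a finite collection of planar sectors $W_i=\{(r,\varphi):0\leq\varphi\leq\theta_i\}$, in polar coordinates. Each angle $\theta_i\in(0,\pi/2)$ is a rational multiple of $\pi$. Each sector has a positive integer weight $m_i$ and is labelled \emph{odd} or \emph{even}. The rays $\{\varphi=\theta_i\}$ are identified to a single ray, the \emph{spine}.

A function on the fan is a collection $w=(w_i)$ of functions which agree on the spine. We consider the problem
\begin{equation}\label{E:fan}
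\begin{cases}
\div\big(Dw_i/\sqrt{1+|Dw_i|^2}\big)=0&\text{in }W_i,\\
w_i=0&\text{on }\{\varphi=0\},\text{ if }W_i\text{ is odd},\\
\del_\varphi w_i=0&\text{on }\{\varphi=0\},\text{ if }W_i\text{ is even},\\
\sum_im_i\,\del_\nu w_i/\sqrt{1+|Dw_i|^2}=0&\text{on the spine},
\end{cases}
\end{equation}
where $\del_\nu=r^{-1}\del_\varphi$. We call the sum in the last line the \emph{flux} of $w$.

\begin{lemma}\label{lemma:unfold}
Write $\theta_i=\pi k_i/N$ with positive integers $k_i,N$, and put $Q:=2\sum_im_ik_i$. Let $w$ be a Lipschitz solution of \eqref{E:fan} on $\{r<R\}$, $R\leq\infty$, with $w(0)=0$, which is $C^1$ on each closed sector away from $0$. Then rotated and reflected copies of the $w_i$ form a function $u:B^2_R(0)\to\A_Q(\R)$ such that $\mathbf{v}(u)$ is stationary and
$$\Lip(u)^2\leq2\sum_im_ik_i\sup|Dw_i|^2.$$
\end{lemma}

\begin{proof}
Extend $w_i$ across $\{\varphi=0\}$ by odd or even reflection, according to its label. After a rotation, this gives a minimal graph over $\{0\leq\varphi\leq2\pi k_i/N\}$. Its two boundary heights belong to $\{\pm h(r)\}$, where $h$ is the trace of $w$ on the spine. Take its $2N$ images under the rotations by multiples of $2\pi/N$ and the reflection in $P_0$, each with weight $m_i$. These images cover almost every point of the disc $2k_i$ times.

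All boundaries lie on the $2N$ curves of height $\pm h(r)$ over the rays $\varphi\in(2\pi/N)\mathbb{Z}$. For each $i$, exactly two of the images end on a given curve, and they are mirror images in the vertical plane containing it. So the values match, with multiplicity, across each ray. The images therefore form a Lipschitz $Q$-valued graph with the stated bound.

By the mirror symmetry, the weighted sum of the conormals along a curve lies in the vertical plane. It is also orthogonal to the curve, which is nowhere vertical. Hence it vanishes as soon as its vertical component does. That component is a multiple of the flux, so Lemma \ref{lemma:balance} applies.
\end{proof}

To solve \eqref{E:fan} we first make it uniformly elliptic. Fix a smooth radial function $F:\R^2\to\R$ with $c\leq D^2F\leq C$ and with $F(\xi)=\sqrt{1+|\xi|^2}$ for $|\xi|\leq3$. An \emph{$F$-solution} is a critical point of $\sum_im_i\int F(Dw_i)$ among $W^{1,2}$ functions on the fan which vanish on the rays $\{\varphi=0\}$ of the odd sectors. An $F$-solution with $|Dw|\leq3$ solves \eqref{E:fan}.

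Weak sub- and supersolutions are defined in the usual way. Suppose a function is $C^2$ on each sector away from $0$, has slope at most $3$, and satisfies the conditions on $\{\varphi=0\}$. Integration by parts shows that it is a supersolution if the first expression in \eqref{E:fan} is $\leq0$ and its flux is $\geq0$. The reverse inequalities give a subsolution.

\begin{lemma}\label{lemma:solve}
\begin{enumerate}
\item[(i)] For admissible Lipschitz data on $\{r=R\}$ there is a unique $F$-solution on $\{r<R\}$. Any sub- and supersolution which are ordered on $\{r=R\}$, and on the rays $\{\varphi=0\}$ of the odd sectors, are ordered on $\{r<R\}$.
\item[(ii)] An $F$-solution is smooth away from the spine, up to the rays $\{\varphi=0\}$. There are $\delta>0$ and $C$ such that, for $2\rho\leq R$, on each closed sector intersected with $\{\rho/2\leq r\leq\rho\}$,
$$\sup|Dw|+\rho^\delta[Dw]_{C^{0,\delta}}\leq C\rho^{-1}\sup_{\{r<2\rho\}}|w|.$$
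\end{enumerate}
\end{lemma}

\begin{proof}
For (i), minimise the strictly convex energy. The comparison principle follows by testing with the positive part of the difference.

For (ii), we use reflection to treat the rays $\{\varphi=0\}$ as interior. Near the spine, let $x$ be the Cartesian coordinate along it in each sector. Translation in $x$ respects the gluing. Difference quotients therefore show that $p:=\del_xw$ is a $W^{1,2}$ function on the fan, and that it solves the linear equation with coefficients $m_iD^2F(Dw_i)$ weakly across the spine. The equation for $w_i$ gives $|D^2w_i|\leq C|Dp|$.

Let $B_s$ be the union of the half-discs of radius $s$ about a point of the spine. The set $B_{2s}\setminus B_s$ is connected, so the Caccioppoli and Poincar\'e inequalities give
$$\int_{B_s}|Dp|^2\leq C\int_{B_{2s}\setminus B_s}|Dp|^2.$$
The same holds for interior discs. By hole-filling \cite{Wid71}, $\int_{B_s}|D^2w|^2$ decays like a power of $s$. Morrey's lemma then gives a H\"older estimate for $Dw_i$ up to the spine. Since $DF(0)=0$, the Caccioppoli inequalities for $w$ and $p$ bound the right-hand side of this estimate linearly by $\sup|w|$. Smoothness away from the spine follows from Schauder theory.
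\end{proof}

Put $\psi_i(\varphi):=\sin\varphi/\sin\theta_i$ on odd sectors and $\psi_i(\varphi):=\cos\varphi/\cos\theta_i$ on even ones. The function
$$U_a:=a\,r\,\psi(\varphi)$$
is linear on each sector. It satisfies the first three conditions in \eqref{E:fan}, and its flux is
\begin{equation}\label{E:flux}
f(a):=\sum_i\frac{m_i\,a\,\psi_i'(\theta_i)}{\sqrt{1+a^2+a^2\psi_i'(\theta_i)^2}}.
\end{equation}
Every $F$-solution which is homogeneous of degree one is some $U_a$. Indeed, its Hessian has rank at most one, and so vanishes by ellipticity.

Let $\mathcal{F}_m$ be the fan with two sectors of angle $\pi/3$, an odd one of weight $m$ and an even one of weight $1$. For this fan $N=3$, $Q=2(m+1)$, and
\begin{equation}\label{E:flux-m}
f(a)=\frac{ma}{\sqrt{3+4a^2}}-\frac{\sqrt{3}\,a}{\sqrt{1+4a^2}}.
\end{equation}

\subsection{Failure of the gradient estimate}

\begin{proof}[Proof of Theorem \ref{thm:B}]
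We use $\mathcal{F}_2$. Put $a_*:=\sqrt5/2$. By \eqref{E:flux-m}, $f<0$ on $(0,a_*)$ and $f(a_*)=0$. The function $U_*:=U_{a_*}$ has slope $\sqrt{5/3}$ on the odd sector and $\sqrt5$ on the even one. So $U_*$ is an $F$-solution, and $U_a$ is a subsolution for $0<a<a_*$. The only homogeneous degree one $F$-solutions between $0$ and $U_*$ are $0$ and $U_*$.

\textbf{Step 1: An entire $F$-solution.} For small $\eps>0$, let $w^\eps$ be the $F$-solution on $\{r<1\}$ with boundary data $U_\eps$. By comparison,
$$U_\eps\leq w^\eps\leq\min\{U_*,2\eps\}.$$
For $\lambda<1$, the $F$-solution $\lambda^{-1}w^\eps(\lambda\,\cdot)$ is at least $U_\eps$ on $\{r=1\}$. Hence it is at least $w^\eps$. Thus $w^\eps/r$ is non-increasing along rays.

By Lemma \ref{lemma:solve}(ii), these rescalings converge as $\lambda\downarrow0$ to a homogeneous $F$-solution between $U_\eps$ and $U_*$. This limit must be $U_*$. So there is a radius $r_\eps$ at which $w^\eps/r=a_*/2$ on the spine, and $r_\eps\leq4\eps/a_*$.

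Let $\eps\to0$. A subsequence of $r_\eps^{-1}w^\eps(r_\eps\,\cdot)$ converges to an $F$-solution $w$ on the whole fan, with $0\leq w\leq U_*$. The ratio $w/r$ is non-increasing along rays, and equals $a_*/2$ on the spine at $r=1$. The limits of $\lambda^{-1}w(\lambda\,\cdot)$ are again homogeneous $F$-solutions, so
\begin{equation}\label{E:limits}
\lambda^{-1}w(\lambda\,\cdot)\to U_*\ \text{ as }\lambda\to0,\qquad\lambda^{-1}w(\lambda\,\cdot)\to0\ \text{ as }\lambda\to\infty.
\end{equation}
The convergence is locally $C^1$ on each closed sector away from $0$.

\textbf{Step 2: The slope of $w$ is at most that of $U_*$.} Lay the fan out in the $(x,y)$-plane as the wedge $\{|y|\leq\sqrt3\,x\}$, with the odd sector in $\{y\leq0\}$. Let $m(y)$ be $2$ for $y<0$ and $1$ for $y>0$. Define
$$p:=w_x,\qquad q:=m\,F_{\xi_2}(Dw),\qquad A:=m\,D^2F(Dw).$$
Both $p$ and $q$ are continuous across the spine, the latter by the flux condition. Both belong to $W^{1,2}_{\rm loc}$ away from $0$. The equation gives $(-q_y,q_x)=A\,Dp$. Hence, weakly in the open wedge,
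$$\div(A\,Dp)=0,\qquad\div\big((\det A)^{-1}A\,Dq\big)=0.$$
By \eqref{E:limits}, $(p,q)\to(0,0)$ at infinity and $(p,q)\to(a_*,q_*)$ at the origin, where $q_*>0$ is the constant value of $q$ for $U_*$.

Suppose that $p$ or $q$ attains its supremum or infimum at a point other than $0$. By the strong maximum principle, this point lies on a boundary ray. Along the lower ray $Dw=p\,(1,1/\sqrt3)$, and along the upper ray $Dw=p\,(1,\sqrt3)$. In particular, along either ray $q$ is a function of $p$ with positive derivative. So at the extremum the derivative of $Dw$ along the ray vanishes. The equation then forces $D^2w=0$ there, which contradicts the Hopf boundary point lemma. We conclude that
$$0<p<a_*,\qquad0<q<q_*.$$
Since $q>0$, we have $w_y>0$. Suppose that $w_y\geq\del_yU_*$ at some point. As $F_{\xi_2}$ is increasing in $\xi_2$, we would have there
$$q\geq\frac{m\,\del_yU_*}{\sqrt{1+p^2+(\del_yU_*)^2}}>\frac{m\,\del_yU_*}{\sqrt{1+a_*^2+(\del_yU_*)^2}}=q_*,$$
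a contradiction. Thus $|Dw|\leq|DU_*|<3$ on each sector, and $w$ solves \eqref{E:fan}.

\textbf{Step 3: Conclusion.} Lemma \ref{lemma:unfold} gives an entire $6$-valued function $u$ with stationary graph and
$$\Lip(u)^2\leq2\big(2\cdot\tfrac53+5\big)<25.$$
Claim (i) follows from \eqref{E:limits}. So does the fact that the tangent cone at $0$ is the cone generated by $U_*$.

The link of this cone has the six vertices of a triangular prism. It consists of the six horizontal edges, with multiplicity $1$, and the six diagonals of the lateral faces, with multiplicity $2$. The horizontal edges span six distinct planes of slope $\sqrt5$, and the diagonals span planes of slope $\sqrt{5/3}$. So the sector over a horizontal edge has angle less than $\pi$ and is the only face in its plane. This proves (ii). Finally, the Lipschitz constant of $u$ on any neighbourhood of $0$ is at least that of the cone.
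\end{proof}

\subsection{Branch points of frequency one}

\begin{prop}\label{prop:slow}
Suppose that the flux \eqref{E:flux} of a fan satisfies
\begin{equation}\label{E:order}
f(a)=\kappa a^{2\ell+1}+O(a^{2\ell+3}),\qquad\kappa>0,\quad\ell\geq1.
\end{equation}
Put $I:=\sum_im_i\int_0^{\theta_i}\psi_i^2$. Then \eqref{E:fan} has a solution $w$ near $0$ such that, as $r\to0$, we have $Dw\to0$ and
\begin{equation}\label{E:asymptotic}
w=(1+o(1))\Big(\frac{I}{\ell\kappa|\log r|}\Big)^{\frac{1}{2\ell}}\,r\,\psi(\varphi),
\end{equation}
uniformly in $\varphi$.
\end{prop}

\begin{proof}
\textbf{Step 1: Barriers.} Let $\chi_i$ be the solution of $\chi_i''+\chi_i=\psi_i$ which has the same parity as $\psi_i$ and vanishes at $\theta_i$. It exists because $\psi_i(\theta_i)=1\neq0$. Integration by parts gives $\chi_i'(\theta_i)=\int_0^{\theta_i}\psi_i^2$. Note also that $|\chi_i|\leq C\psi_i$ on $[0,\theta_i]$.

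Put $t:=-\log r$ and fix $\lambda,\mu>0$. Let $a(t)$ be a positive solution of $a'=-\mu a^{2\ell+1}$, so that
\begin{equation}\label{E:a}
a(t)=(1+o(1))(2\ell\mu t)^{-\frac{1}{2\ell}}\qquad\text{as }t\to\infty.
\end{equation}
Consider
$$\bar{w}:=r\big(a\psi+\lambda a'\chi\big).$$
This is a function on the fan, and it satisfies the conditions on $\{\varphi=0\}$. In the rest of this step, $o(1)$ refers to the limit $a\to0$.

For any $v(t,\varphi)$ we have $r\Delta(rv)=v_{tt}-2v_t+v+v_{\varphi\varphi}$. Also $a''$ and $a'''$ are $o(|a'|)$. Since $r\psi$ is linear on each sector, $D\bar{w}=O(a)$ and $rD^2\bar{w}=O(|a'|)$. Therefore
\begin{equation}\label{E:interior}
r\Big(\Delta\bar{w}-\frac{D^2\bar{w}(D\bar{w},D\bar{w})}{1+|D\bar{w}|^2}\Big)=(\lambda-2+o(1))\,a'\,\psi.
\end{equation}
On an odd sector, the error term is odd in $\varphi$ and its $\varphi$-derivative is $o(|a'|)$. This is why it is $o(|a'|)\psi$ up to the ray $\{\varphi=0\}$.

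On the spine, $\del_r\bar{w}=a-a'$ and $\del_\nu\bar{w}_i=a\psi_i'(\theta_i)+\lambda a'\chi_i'(\theta_i)$. So the flux of $\bar{w}$ is
\begin{equation}\label{E:barrier-flux}
f(a)+(\lambda I+o(1))a'=(\kappa-\lambda\mu I+o(1))\,a^{2\ell+1}.
\end{equation}
Recall that $a'<0$. By \eqref{E:interior} and \eqref{E:barrier-flux}, once $a$ is below a threshold depending on $(\lambda,\mu)$:
\begin{itemize}
\item $\bar{w}$ is a supersolution if $\lambda>2$ and $\lambda\mu I<\kappa$;
\item $\bar{w}$ is a subsolution if $\lambda<2$ and $\lambda\mu I>\kappa$.
\end{itemize}

\textbf{Step 2: The solution.} Fix one pair $(\lambda,\mu)$ of each type. Choose small initial values $a(0)$ such that the subsolution lies below the supersolution on $\{r=1\}$. Let $w$ be the $F$-solution on $\{r<1\}$ with the boundary values of the supersolution. By comparison and \eqref{E:a},
$$c\,t^{-\frac{1}{2\ell}}\leq\frac{w}{r\psi}\leq C\,t^{-\frac{1}{2\ell}}\qquad\text{for }t\geq1.$$
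Lemma \ref{lemma:solve}(ii) gives $Dw\to0$ at the origin. So $w$ solves \eqref{E:fan} near $0$.

Now take any other pair $(\lambda,\mu)$ of either type. On a sufficiently small circle $\{r=r_1\}$, the ratio $w/(r\psi)$ lies between two positive constants which are far below the threshold for this pair. We can therefore choose $a(-\log r_1)$ so that the new barrier bounds $w$ on this circle, and hence on $\{r<r_1\}$. The asymptotic formula \eqref{E:a} does not depend on this choice. Pairs of both types accumulate at $(2,\kappa/2I)$, and \eqref{E:asymptotic} follows.
\end{proof}

It remains to find fans which satisfy \eqref{E:order}.

\begin{lemma}\label{lemma:arithmetic}
The fan $\mathcal{F}_3$ satisfies \eqref{E:order} with $\ell=1$. For every $J\geq1$ there is a fan satisfying \eqref{E:order} with some $\ell\geq J$.
\end{lemma}

\begin{proof}
For $m=3$, \eqref{E:flux-m} gives $f(a)=\frac{4}{\sqrt3}a^3+O(a^5)$.

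For the second claim, let $\phi$ be Euler's totient function. The ratio $N/\phi(N)$ is unbounded as $N$ runs over the products of the first primes. So we may choose an even $N$ with $N/2-1>J\phi(N)$. For $1\leq j<N/2$, put $\beta_j:=\pi j/N$ and
$$f_j(a):=\frac{a\cot\beta_j}{\sqrt{1+a^2/\sin^2\beta_j}}.$$
An odd sector of angle $\beta_j$ and weight $1$ contributes $f_j$ to the flux. An even sector of angle $\pi/2-\beta_j$ and weight $1$ contributes $-f_j$. Hence every non-trivial integer combination $\sum_jc_jf_j$ is the flux of a fan.

Each Taylor coefficient of $f_j$ is a rational multiple of $\cot\beta_j$ times a power of $\sin^{-2}\beta_j$. With $\omega:=e^{2\pi\mathrm{i}j/N}$, we have
$$\cot\beta_j=\mathrm{i}\,\frac{\omega+1}{\omega-1},\qquad\sin^2\beta_j=\frac{2-\omega-\omega^{-1}}{4}.$$
So all these coefficients lie in $\mathrm{i}\,\mathbb{Q}(e^{2\pi\mathrm{i}/N})$, a rational vector space of dimension $\phi(N)$. The vanishing of the coefficients of $a,a^3,\dotsc,a^{2J-1}$ in $\sum_jc_jf_j$ is thus a system of at most $J\phi(N)$ rational linear equations in $N/2-1$ unknowns. It has a non-zero integer solution.

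The $f_j$ are linearly independent, because their analytic continuations have distinct singular points $\pm\mathrm{i}\sin\beta_j$. So the resulting odd analytic function is not identically zero. Its first non-zero coefficient is positive after changing the signs of all the $c_j$, if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take a fan from Lemma \ref{lemma:arithmetic} and the solution $w$ from Proposition \ref{prop:slow}, and apply Lemma \ref{lemma:unfold}. For $\mathcal{F}_3$ this gives $Q=8$ and $\ell=1$. Since $Dw\to0$ at the origin, a dilation produces $u$ on $B^2_2(0)$ with $\Lip(u)\leq L$.

The asserted convergence is \eqref{E:asymptotic}, and the limit is the $Q$-valued function generated by a positive multiple of $r\psi$. In particular $u(rx)/r\to0$ and $Du\to0$, so $Q|P_0|$ is the unique tangent cone at $0$. The origin is singular, since at a regular point the height over the tangent plane would be $O(r^2)$.
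\end{proof}

\end{document}
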